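\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{propo}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rk}[theo]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ent}{\operatorname{Ent}}

\title{Self-attracting diffusions without convexity:\\
Time reversal and almost sure convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the self-interacting diffusion on $\R^d$ given by
\[
\dd X_t=\dd B_t-\Bigl(\int_0^t\nabla W(X_t-X_s)\,\dd s\Bigr)\dd t .
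\]
We prove that $X$ converges almost surely, in every dimension, when the smooth
potential $W$ has a strict global minimum at the origin, is not extremely flat
there, and either tends to infinity or has sufficiently decaying derivatives.
No convexity, monotonicity or symmetry is assumed, and interactions of finite
range are allowed. The same holds on every compact manifold, also for weaker
reinforcement. Finally, we prove Gauthier's conjecture that, for trigonometric
interactions, convergence is decided by the sign of $W''(0)$. The proofs rest on
a time-reversal inequality which bounds the height climbed by the particle by
the information needed to describe the potential it has created.
\end{abstract}

\section{Introduction}

Diffusions which interact with their own past go back to Norris, Rogers and
Williams \cite{NRW} and to Durrett and Rogers \cite{DR}. In the Brownian polymer
of \cite{DR}, the drift is the sum of the forces exerted by all earlier
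positions. For a force deriving from a potential $W$, the equation reads
\begin{equation}\label{eq:X}
\dd X_t=\dd B_t-\nabla U_t(X_t)\,\dd t,\qquad U_t(x)=\int_0^tW(x-X_s)\,\dd s .
\end{equation}
When the force is attracting, this describes an organism drawn to a substance
that it secretes. The basic question is whether the particle ends up caught by
its own trace, so that $X_t$ converges. Cranston and Le Jan \cite{CLJ} proved
this on the line for $W(x)=cx^2$ and $W(x)=c|x|$, and Raimond \cite{R97} treated
$c|x|$ in higher dimension. Herrmann and Roynette \cite{HR} obtained convergence
on the line for odd, monotone, bounded forces which are not too flat at the
origin; rates are given in \cite{HS}. In all these works $W$ is convex. Without
convexity, the results we know of concern kernels of a special algebraic form:
the cosine kernel on spheres \cite{G} and product kernels on the circle
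\cite{GM}. To our knowledge, almost sure convergence had not been proved for any
interaction of finite range, even on the line. For repelling forces and for
discrete models, see \cite{MT,P}.

A second family of models uses the empirical measure
$\mu_t=\frac1t\int_0^t\delta_{X_s}\dd s$ and a weight $g$:
\begin{equation}\label{eq:g}
\dd X_t=\dd B_t-g(t)\nabla W*\mu_t(X_t)\,\dd t .
\end{equation}
On compact manifolds, it was analysed by Bena\"im, Ledoux and Raimond
\cite{BLR,BR} for constant $g$, and in \cite{R09,HoR} for $g$ of at most
logarithmic growth. Kleptsyn and Kurtzmann \cite{KK} dealt with uniformly convex
potentials on $\R^d$. These methods require the particle to reach equilibrium
before the potential changes. This fails for a non-convex $W$ when $g$ grows
like a power. Chambeu and Kurtzmann \cite{CK} allowed both fast weights and
non-convex potentials on $\R^d$, but replaced $\mu_t$ by the Dirac mass at its
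mean, which makes the problem finite-dimensional. They pointed to interaction
with the whole occupation measure on a non-compact space as the difficult case.

Our goal is to prove almost sure convergence in that case. The idea is the
following. Normalize $W$ by $W(0)=0$. Then the particle never changes the
potential at the place where it stands, so $U_t(X_t)$ is the net height that it
has climbed. A diffusion in a prescribed potential seldom climbs. A diffusion
which builds its own potential may do so, but we show that the gain is at most
the information needed to describe $U_t$. As $W$ is smooth, this is at most
$t^\eps$ per unit of volume visited. Unless the range grows linearly,
$\int_0^tW(X_t-X_s)\,\dd s$ is thus much smaller than $t$, and this forces
convergence.

Comparing a path with its reversal is the method of the fluctuation theorems
\cite{Cr,LS}, and the principle that feedback is paid for by information appears
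in Sagawa and Ueda \cite{SU}. We also borrow the forward--backward decomposition
of Lyons and Zheng \cite{LZ}, the Gaussian mixture bounds of statistical learning
\cite{SKF}, and the scheme of repeated trapping attempts used for reinforced
walks \cite{PV}.

Section~\ref{s:results} contains the hypotheses and the statements. In
Section~\ref{s:obs} we explain why a bound on $U_t(X_t)$ suffices.
Section~\ref{s:rev} establishes the time-reversal inequality. It is applied to
attracting potentials in Section~\ref{s:asym}, and to periodic ones in
Section~\ref{s:per}.

\section{Assumptions and main results}\label{s:results}

We write $(\cdot,\cdot)$ for the scalar product, and $c,C$ for positive
constants which may change from line to line. Let $W\in C^\infty(\R^d)$ with
$W(0)=0$, and set $w(r)=\inf_{|x|\ge r}W(x)$. We consider the following
conditions.
\begin{enumerate}
\item[(1)] (\emph{regularity}) There is $\alpha\in\R$ such that
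$|\nabla^jW(x)|\le C_j(1+|x|)^{\alpha-j}$ for all $j\ge1$.
\item[(2)] (\emph{attraction}) $w(r)>0$ for all $r>0$, and
$\int_0^1\log\log\bigl(e+1/w(r)\bigr)\dd r<\infty$.
\item[(3)] (\emph{tail}) Either $W(x)\to\infty$ as $|x|\to\infty$, or (1) holds
with some $\alpha<3-d$.
\end{enumerate}
The integral in (2) is finite when $w(r)\ge\exp(-r^{-k})$ near $0$ for some $k$,
which is the flatness allowed in \cite{HR}.

\begin{theo}\label{th:main}
Assume (1)--(3). In every dimension, \eqref{eq:X} has a unique global strong
solution, and $X_t$ converges almost surely to a finite limit $X_\infty$. If
$w(r)\ge cr^p$ for small $r$, then a.s.\
$|X_t-X_\infty|=O(t^{-1/p+\eps})$ for every $\eps>0$.
\end{theo}

Conditions (1) and (3) hold whenever $\nabla W$ has compact support. Other
examples are $1-e^{-|x|^2}$, $\log(1+|x|^2)$, every polynomial which tends to
$+\infty$ and vanishes only at $0$, and the smoothed Coulomb potential
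$1-(1+|x|^2)^{-1/2}$ on $\R^3$. The potential may have many local minima, and
the force may be repelling at some distances.

\begin{rk}
Some strictness of the minimum is needed: convergence can fail when the force
vanishes near the origin \cite{CLJ}. We do not treat non-smooth potentials such
as $|x|$, and we do not know whether (3) can be removed. Among power-law tails,
it excludes only $W\approx1-|x|^\alpha$ with $d\ge4$ and $3-d\le\alpha<0$.
Without (3), we prove that $X$ converges unless the volume of its range grows
linearly (Proposition~\ref{p:dich}).
\end{rk}

On a compact Riemannian manifold without boundary, we replace $W(x-y)$ by a
smooth kernel $W(x,y)$ with $W(y,y)=0$. Gradients act on $x$, the noise is the
Riemannian Brownian motion, and $w(r)=\inf\{W(x,y):\dist(x,y)\ge r\}$.

\begin{theo}\label{th:weight}
Let $g(t)=t\,a(t)$, where $a\in C^1(\R_+)$ is non-increasing and
$a(t)\ge c(1+t)^{\gamma-1}$ for some $\gamma\in(0,1]$. Assume (2) and one of the
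following:
\begin{enumerate}
\item[(i)] the state space is a compact Riemannian manifold;
\item[(ii)] the state space is $\R^d$, (1) holds, and $W=W_0+\chi$ with
$\chi\in C_c^\infty$ and $c\,\mathrm{Id}\le\nabla^2W_0\le C\,\mathrm{Id}$.
\end{enumerate}
Then the solution of \eqref{eq:g} converges almost surely. If $w(r)\ge cr^p$ for
small $r$, the rate is $O(t^{-\gamma/p+\eps})$ for every $\eps>0$.
\end{theo}

The decomposition in (ii) is the one used in \cite{CK}. In our last result, the
minimum at the origin need not be global.

\begin{theo}\label{th:per}
Let $d=1$ and let $W$ be a trigonometric polynomial with $W(0)=W'(0)=0$. If
$W''(0)>0$, the solution of \eqref{eq:X} converges almost surely. If $W''(0)<0$,
almost surely it has no finite limit.
\end{theo}

Gauthier \cite{G} conjectured that the solution of
\[
\dd X_t=\sigma\,\dd B_t+\sum_{k=1}^nka_k\int_0^t\sin(k(X_t-X_s))\,\dd s\,\dd t
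\]
converges a.s.\ if $\sum k^2a_k<0$, and does not converge if $\sum k^2a_k>0$.
After a linear time change, this is Theorem~\ref{th:per} with
$W(x)=\sigma^{-4}\sum a_k(\cos kx-1)$. In the second case we do not investigate
whether $X_t$ can tend to $\pm\infty$.

\section{A motivating observation}\label{s:obs}

From now on, $E$ is either $\R^d$, where we put $W(x,y)=W(x-y)$, or a compact
manifold. For a continuous path $\omega$ in $E$, let
\[
\Psi(t)=\int_0^tW(\omega_t,\omega_u)\,\dd u .
\]
For $\omega=X$, this is $U_t(X_t)$. In the quadratic case, $|X_t-X_\infty|^2$ is
typically of order $1/t$, and so $\Psi(t)$ is of order $\log t$. We show that any
bound $t^\theta$ with $\theta<1$ already implies convergence.

Assume (2) and let $u\le s\le t$. One of the points $\omega_s,\omega_t$ is at
distance at least $\frac12\dist(\omega_s,\omega_t)$ from $\omega_u$. Integrating
over $u\in[0,s]$ and using $W\ge0$, we get
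\begin{equation}\label{eq:two}
s\,w\bigl(\tfrac12\dist(\omega_s,\omega_t)\bigr)\le\Psi(s)+\Psi(t).
\end{equation}

\begin{lemma}\label{l:det}
Assume (2), and let $A>0$ and $\theta\in(0,1)$. There is a function $\delta$,
depending only on $A,\theta,w$ and tending to $0$ at infinity, with the following
property. If $s$ is large and $\Psi(u)\le Au^\theta$ for all $u\in[s,t]$, then
$\dist(\omega_s,\omega_t)\le\delta(s)$. If $w(r)\ge cr^p$ for small $r$, one can
take $\delta(s)=Cs^{-(1-\theta)/p}$.
\end{lemma}

\begin{proof}
Let $\beta=(1+\theta)/(2\theta)>1$ and $s_i=s^{\beta^i}$. For $s_i\le t$, let
$r_i$ be half the distance between the positions at times $s_i$ and
$s_{i+1}\wedge t$. By \eqref{eq:two},
\[
w(r_i)\le2As_i^{-(1-\theta)/2}\le\exp(-\beta^{i+i_0}),
\]
for some integer $i_0=i_0(s)$ tending to infinity with $s$. As $w$ is
non-decreasing, $r_i$ is at most the Lebesgue measure of
$\{r\le1:\log\log(e+1/w(r))\ge(i+i_0)\log\beta\}$. By (2), $\sum r_i$ is thus
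bounded by the tail of a convergent series. For the last assertion, use
$s_i=2^is$ instead.
\end{proof}

Note that the proof uses $W$ only at pairs of points of the path.

\section{Study of the reversed process}\label{s:rev}

\subsection{The time-reversal inequality}

Here $W$ is smooth and $W(y,y)=0$; its sign plays no role. If $E=\R^d$, let
$q(x)=\frac12(x,Hx)$, where $H$ is a symmetric non-negative matrix, possibly
zero. On a manifold, let $q=0$. Let $m=e^{-2q}\dd x$, normalized if it is finite,
and let $\QQ_x$ be the law of the diffusion with generator
$\mathcal L=\frac12\Delta-(\nabla q,\nabla)$ started at $x$. Fix $t>0$ and write
$\bar\omega_s=\omega_{t-s}$. By reversibility, $\int\QQ_x\,m(\dd x)$ is invariant
under $\omega\mapsto\bar\omega$.

We consider a non-exploding solution of
\begin{equation}\label{eq:gen}
\dd X_s=\dd B_s-\nabla q(X_s)\,\dd s-a(s)\nabla U_s(X_s)\,\dd s,\qquad
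U_s=U_0+\int_0^sW(\cdot,X_u)\,\dd u,
\end{equation}
where $a$ is $C^1$ with values in $(0,1]$. The smooth function $U_0$ and the
point $X_0$ are $\mathcal F_0$-measurable, with an arbitrary joint law. We only
assume that $X_0$ has a density $\rho$ with respect to $m$. Put
\[
\mathcal H=a(t)U_t(X_t)-a(0)U_0(X_0)-\int_0^ta'(s)U_s(X_s)\,\dd s .
\]

Fix a probability measure $\Pi$ on $C^2(E)$, to be chosen later. Let
$U\in C^2(E)$ and let $\omega:[0,t]\to E$ be continuous. Call a law $\nu$ of a
random function $\Phi\in C^2(E)$ \emph{admissible} if, on some neighbourhood of
the range of $\omega$, the $C^2$ norm of $\Phi$ is square integrable and the mean
of $\Phi$ differs from $U$ by a constant. The \emph{cost} of $U$ along $\omega$ is
\begin{equation}\label{eq:K}
K(U,\omega)=\inf_{\nu\text{ admissible}}\Bigl\{\Ent(\nu\,|\,\Pi)
+\frac12\int\!\!\int_0^t|\nabla\Phi-\nabla U|^2(\omega_s)\,\dd s\,\nu(\dd\Phi)\Bigr\},
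\end{equation}
where $\Ent$ denotes relative entropy.

To control the speed of $X$ in $\R^d$, we use one more functional. For $\eta>0$,
let
\[
S_\eta(\omega)=\sup\sum_i\bigl(|\omega_{t_i}-\omega_{s_i}|-\tfrac12\bigr)_+,
\]
the supremum being taken over finite families of non-overlapping intervals
$[s_i,t_i]\subset[0,t]$ of length at most $\eta$. It is convex, and invariant
under time reversal and translations.

\begin{lemma}\label{l:S}
There is $C_0=C_0(d)$ with the following property. For every $\lambda>0$, one can
find $\eta\in(0,1]$ such that $\E e^{\lambda S_\eta(B)}\le e^{C_0t}$ for all
$t\ge1$.
\end{lemma}

\begin{proof}
Let $\xi_1,\xi_2,\dots$ be the durations of the successive displacements of $B$
of size $1/8$. They are i.i.d. If an interval contains exactly $n$ complete
displacements, the increment of $B$ over it is at most $(n+3)/8$. So $S_\eta(B)$
is at most the number of displacements completed by time $t$ with $\xi_i\le\eta$,
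and
\[
e^{\lambda S_\eta(B)}\le e^t\sum_{n\ge0}\prod_{i\le n}
\exp(\lambda\mathbf 1_{\{\xi_i\le\eta\}}-\xi_i).
\]
For small $\eta$, each factor has mean at most $(1+\E e^{-\xi_1})/2<1$.
\end{proof}

\begin{propo}\label{p:rev}
Let $\psi>0$ be a probability density with respect to $m$. Let $J=0$ or, if
$E=\R^d$ and $t\ge1$, let $J=\lambda S_\eta-C_0t$ with $\lambda,\eta$ as in
Lemma~\ref{l:S}. There is a random variable $\Lambda$ with $\E e^\Lambda\le1$
such that a.s.
\begin{equation}\label{eq:rev}
2\mathcal H+J(2X-B)\le K(U_t,X)+\log\frac{\rho(X_0)}{\psi(X_t)}+\Lambda .
\end{equation}
\end{propo}

\begin{proof}
When $J=0$, all the terms containing $J$ are to be omitted. For a time-dependent
potential $V$ and a continuous path $\omega$, define
\[
\mathcal A(V,\omega)=V_0(\omega_0)-V_t(\omega_t)+\int_0^t
\bigl(\partial_sV_s+\mathcal LV_s-\tfrac12|\nabla V_s|^2\bigr)(\omega_s)\,\dd s .
\]
This contains no stochastic integral, and it is unchanged when a function of time
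alone is added to $V$.

\emph{The forward process.} Let $V_s=a(s)U_s$. By It\^o's formula,
\[
-\mathcal A(V,X)=\int_0^t(\nabla V_s(X_s),\dd B_s)
-\frac12\int_0^t|\nabla V_s(X_s)|^2\dd s .
\]
Apply Girsanov's theorem up to the time when the last integral reaches $n$, and
let $n\to\infty$. For every measurable $F\ge0$, we get
\begin{equation}\label{eq:fwd}
\E\bigl[e^{-\mathcal A(V,X)}F(X)\bigr]\le\int\QQ_x[F]\,\rho(x)\,m(\dd x).
\end{equation}

\emph{The erasing process.} For a deterministic $\Phi\in C^2(E)$ and a path
$\omega$, put
\[
V^\Phi_s=a(t-s)\Bigl(\Phi-\int_0^sW(\cdot,\omega_u)\,\dd u\Bigr),\qquad
\beta^\Phi_s=\omega_s-\omega_0+\int_0^s\nabla(q+V_u^\Phi)(\omega_u)\,\dd u,
\]
the second definition being needed only in $\R^d$. The potential $V^\Phi$ is
adapted. Under $\QQ_x$, It\^o's formula shows that $e^{\mathcal A(V^\Phi,\omega)}$
is the exponential local martingale which adds the drift $-\nabla V^\Phi$, and
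which turns $\beta^\Phi$ into a Brownian motion. By the same localization and
Lemma~\ref{l:S}, the functional
\[
Z(\omega)=\int\exp\bigl(\mathcal A(V^\Phi,\omega)+J(\beta^\Phi)\bigr)\,\Pi(\dd\Phi)
\]
satisfies $\QQ_x[Z]\le1$ for all $x$. Define
\[
\Lambda=\log Z(\bar X)-\mathcal A(V,X)+\log\frac{\psi(X_t)}{\rho(X_0)} .
\]
By \eqref{eq:fwd} and reversibility,
\[
\E e^\Lambda\le\int\QQ_x[Z(\bar\omega)\psi(\bar\omega_0)]\,m(\dd x)
=\int\QQ_x[Z]\,\psi(x)\,m(\dd x)\le1 .
\]

\emph{Comparison.} We now argue path by path. For $\omega=\bar X$ and $\Phi=U_t$,
we have $V_s^\Phi=V_{t-s}$. Reversing time preserves the terms $\mathcal LV$ and
$|\nabla V|^2$ of $\mathcal A$, and changes the sign of the others. Moreover,
$\partial_sV_s(X_s)=a'(s)U_s(X_s)$, because $W$ vanishes on the diagonal. Hence
\[
\mathcal A(V^{U_t},\bar X)-\mathcal A(V,X)=2\mathcal H .
\]
By \eqref{eq:gen}, we also have $\beta_s^{U_t}=(2X-B)_{t-s}-(2X-B)_t$.

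The path $\beta^\Phi$ is affine in $\Phi$. So is $\mathcal A(V^\Phi,\bar X)$,
apart from the quadratic term $-\frac12\int_0^ta(s)^2|\nabla\Phi(X_s)|^2\dd s$.
As $J$ is convex and $a\le1$, every admissible $\nu$ satisfies
\begin{multline*}
\int\bigl(\mathcal A(V^\Phi,\bar X)+J(\beta^\Phi)\bigr)\nu(\dd\Phi)\\
\ge\mathcal A(V,X)+2\mathcal H+J(2X-B)
-\frac12\int\!\!\int_0^t|\nabla\Phi-\nabla U_t|^2(X_s)\,\dd s\,\nu(\dd\Phi).
\end{multline*}
By the entropy inequality, the left-hand side is at most
$\log Z(\bar X)+\Ent(\nu\,|\,\Pi)$. Optimizing over $\nu$ gives \eqref{eq:rev}.
\end{proof}

\subsection{The cost of a smooth potential}

A \emph{cube of level} $n\ge0$ is a set $Q=2^n(z+[-1,1]^d)$ with
$z\in\mathbb Z^d$. Given a path $\omega$ on $[0,t]$, let $\mathcal C_n$ be the set
of cubes of level $n$ that it meets, and let $\ell_Q$ be the time it spends in
$Q$. We call $R=|\mathcal C_0|$ the \emph{volume of the range}. Note that
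$|\mathcal C_n|\le CR$ for all $n$. For a cube of level $n$, put
$\|F\|_Q=\max_{0\le i\le k}2^{ni}\sup_Q|\nabla^iF|$.

\begin{lemma}\label{l:code}
For every $\eps\in(0,1)$, there exist $k$, $C$ and $\Pi$ with the following
property. If $F_0,\dots,F_{n_*}$ are smooth and $U-\sum F_n$ is constant near the
range of $\omega$, then
\[
K(U,\omega)\le C\sum_{n\le n_*}\sum_{Q\in\mathcal C_n}
\bigl(n+(1+\|F_n\|_Q+\ell_Q)^\eps\bigr).
\]
\end{lemma}

\begin{proof}
Choose an integer $b\ge4$ with $3/(2b-6)\le\eps$, and let $k=d(b+1)$. Let
$\varphi\in C_c^\infty((-1,1)^d)$ satisfy $\sum_z\varphi^2(\cdot-z)=1$. Let
$(f_j)_{j\ge1}$ be the real Fourier basis of $[-1,1]^d$, ordered by frequency, and
set $e_{Q,j}(x)=(\varphi f_j)(2^{-n}x-z)$. These functions are supported in $Q$,
and $\|e_{Q,j}\|_{C^2}\le Cj^2$. Expanding $\varphi(y)F_n(2^n(y+z))$ in Fourier
series gives
\[
F_n=\sum_{Q\text{ of level }n}\ \sum_jc_{Q,j}e_{Q,j},\qquad
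|c_{Q,j}|\le C\|F_n\|_Q\,j^{-b-1}.
\]

Independently for each cube $Q$ of each level $n$, draw an amplitude $A_Q$. It
equals $l\ge1$ with probability $2^{-n-1}/(l(l+1))$, and $0$ otherwise. Given
$A_Q$, let the $\theta_{Q,j}$ be independent centred Gaussian variables with
variances $A_Q^2j^{-2b}$. Almost surely, each compact set meets only finitely many
cubes with $A_Q\ne0$, and $\Phi=\sum\theta_{Q,j}e_{Q,j}$ is of class $C^2$. Let
$\Pi$ be its law.

We construct $\nu$ by changing the law of these variables, independently for each
cube. Then $\Ent(\nu\,|\,\Pi)$ is at most the sum of the relative entropies of the
changes. We leave unchanged the cubes which do not meet the path. For
$Q\in\mathcal C_n$ with $n>n_*$, we set $A_Q=0$; the total cost is at most
$\sum_n2^{-n}|\mathcal C_n|\le CR$. For $Q\in\mathcal C_n$ with $n\le n_*$, we set
$A_Q=l:=\lceil1+\|F_n\|_Q+\ell_Q\rceil$, which costs at most $C(n+1+\log l)$. We
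then take the $\theta_{Q,j}$ independent and Gaussian, with means $c_{Q,j}$ and
variances $v_j=\min(l^2j^{-2b},l^{-1}j^{-6})$. Their relative entropy is at most
\[
\frac12\sum_j\Bigl(\frac{c_{Q,j}^2}{l^2j^{-2b}}+\log^+(l^3j^{6-2b})\Bigr)
\le C+Cl^{3/(2b-6)}\le Cl^\eps .
\]
The resulting $\nu$ is admissible. Each of these last cubes contributes at most
$C\ell_Q\sum_jv_jj^4\le C$ to the second term of \eqref{eq:K}.
\end{proof}

\begin{coro}\label{c:cost}
For every small $\eps>0$, one can choose $\Pi$ and $k$ so that the following hold.
\begin{enumerate}
\item[(i)] If $E$ is compact, or if $\omega$ stays in a fixed ball of $\R^d$, then
$K(U,\omega)\le C(1+t+\|U\|_{C^k})^\eps$. In the second case the norm is taken on
a fixed larger ball.
\item[(ii)] If $W$ satisfies (1) and $U=\int_0^tW(\cdot-\omega_s)\,\dd s$, then
$K(U,\omega)\le CR^{1-\eps}(R+t)^\eps$. Here $C$ depends on $W$ only through the
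constants in (1).
\end{enumerate}
\end{coro}

\begin{proof}
(i) In $\R^d$, take $n_*=0$. For a manifold, embed it in a Euclidean space, extend
$U$ by means of a tubular neighbourhood and a cutoff, and restrict $\Phi$ to $E$.

(ii) We may increase $\alpha$ so that $\alpha\ge1$. A dyadic partition of unity
gives $W=\sum_{n\ge0}W^{(n)}$ with $2^{ni}|\nabla^iW^{(n)}|\le C_i2^{n\alpha}$ for
all $i\ge0$. Here $W^{(n)}$ is supported in $\{|x|\le2^{n+1}\}$, and also in
$\{|x|\ge2^{n-1}\}$ if $n\ge1$. Let $F_n=\int_0^tW^{(n)}(\cdot-\omega_s)\,\dd s$.
Let $n_*$ be the largest $n\geq 1$ such that the range has diameter at least
$2^{n-2}$, and $n_*=0$ if there is none. For $n>n_*$, the function $F_n$ vanishes
within distance $1/2$ of the range.

Let $n\le n_*$. As the range is connected, at least $c2^n$ cubes of $\mathcal C_0$
lie within distance $2^n$ of any $Q\in\mathcal C_n$. So
$|\mathcal C_n|\le C2^{-n}R$. Let $\ell_Q^*$ be the time spent within distance
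$2^{n+1}$ of $Q$. Then $\|F_n\|_Q+\ell_Q\le C2^{n\alpha}\ell_Q^*$ and
$\sum_{Q\in\mathcal C_n}\ell_Q^*\le Ct$. By concavity, level $n$ contributes at
most
\[
C(n+2^{n\alpha\eps})\,2^{-n(1-\eps)}R^{1-\eps}(R+t)^\eps
\]
to the bound of Lemma~\ref{l:code}. This is summable when $\eps(1+\alpha)<1$.
\end{proof}

\subsection{From fixed times to all times}

Let $M,L\ge1$, and cut each interval $[n,n+1]$ into $\lceil(M+n)^L\rceil$ equal
parts. Applying Proposition~\ref{p:rev} on intervals $[s,t]$ with endpoints in this
grid gives variables $\Lambda_{s,t}$. By Markov's inequality, for any $\eps>0$, the
sum of the probabilities $\PP(\Lambda_{s,t}>(M+t)^\eps)$ is finite and tends to $0$
as $M\to\infty$. Suppose that
\begin{equation}\label{eq:hol}
u\mapsto U_u(X_u)\text{ is $\tfrac13$-H\"older on $[n,n+1]$, with constant }(M+n)^{L/3}.
\end{equation}
Then this function varies by at most $1$ between neighbouring grid points. Bounds
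on it therefore extend to all times, by rounding times down to the grid. We call
this the \emph{grid argument}.

If $q=0$ and $L$ is large, It\^o's formula and Kolmogorov's criterion show that
\eqref{eq:hol} holds outside an event of probability $O((M+n)^{-2})$, as long as
$|\nabla U_u(X_u)|+|\Delta U_u(X_u)|$ is bounded by a fixed power of $M+u$. With
$M=1$, the grid argument gives almost sure bounds for large times. With
$M\to\infty$, it gives bounds for all times, with probability tending to $1$.

\section{Asymptotics}\label{s:asym}

Until the proof of Theorem~\ref{th:main} is complete, $X$ solves \eqref{eq:X} in
$\R^d$. Let $R_t$ be the volume of its range at time $t$, and $\Psi(t)=U_t(X_t)$.
Put $\sigma_0=0$ and
\[
\sigma_{i+1}=\inf\{t>\sigma_i:|X_t-X_{\sigma_i}|=1\},\qquad
N_t=\max\{i:\sigma_i\le t\}.
\]
Let $N_t^\eta$ be the number of $i<N_t$ with $\sigma_{i+1}-\sigma_i\le\eta$. Then
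$R_t\le C(1+N_t)$ and $N_t\le N_t^\eta+t/\eta$.

\subsection{Existence and growth of the range}

\begin{propo}\label{p:range}
Assume (1) and $W\ge0$. Then \eqref{eq:X} has a unique global strong solution.
Almost surely, for every $\eps\in(0,1)$,
\[
N_t=O(t),\qquad\lim_{\eta\to0}\limsup_{t\to\infty}\frac{N_t^\eta}t=0,\qquad
\Psi(t)=O(R_t^{1-\eps}t^\eps).
\]
\end{propo}

\begin{proof}
The drift is locally Lipschitz, so there is a unique solution up to explosion.
Suppose first that it does not explode. By translation invariance, we may give
$X_0$ the density $\psi(x)=c(1+|x|)^{-d-1}$. We use Proposition~\ref{p:rev} with
$q=0$, $a=1$ and $\rho=\psi$. Then $\mathcal H=\Psi(t)\ge0$, and the logarithm in
\eqref{eq:rev} is at most $(d+1)\log(2+N_t)$. By convexity,
\[
N_t^\eta\le2S_\eta(X)\le S_\eta(B)+S_\eta(2X-B).
\]
Together with Corollary~\ref{c:cost}(ii), this gives, for $t\ge1$,
\begin{equation}\label{eq:fast}
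\lambda N_t^\eta\le C_1(N_t+t)+\Lambda+J(B),
\end{equation}
where $C_1$ does not depend on $\lambda$, and $\E e^{J(B)}\le1$. Take
$\lambda=2C_1$ and use $N_t\le N_t^\eta+t/\eta$. We obtain
\begin{equation}\label{eq:tail}
\PP\bigl(N_t>C(t+x)\bigr)\le2e^{-x}\qquad(x\ge0),
\end{equation}
where $C$ depends only on $d$ and on the constants in (1).

Now multiply $W$ by $\phi(\cdot/n)$, where $\phi\ge0$ is a smooth cutoff equal to
$1$ on the unit ball. The new potentials give non-exploding solutions, and satisfy
(1) uniformly in $n$, with exponent $\alpha\vee1$. These solutions agree with $X$
until the range has diameter $n$. So \eqref{eq:tail} rules out explosion.

The first two estimates follow from \eqref{eq:tail} and \eqref{eq:fast}, by the
Borel--Cantelli lemma at integer times and by letting $\lambda\to\infty$. In
particular, $R_t=O(t)$, and the derivatives of $U_t$ at $X_t$ grow at most
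polynomially. The third estimate follows for small $\eps$ from \eqref{eq:rev} with
$J=0$, Corollary~\ref{c:cost}(ii) and the grid argument. It extends to all $\eps$
because $R_t=O(t)$.
\end{proof}

\begin{propo}\label{p:dich}
Assume (1) and (2). Almost surely on the event $\{\liminf R_t/t=0\}$, the process
converges, with the rate stated in Theorem~\ref{th:main}. If $W$ tends to
infinity, this event has probability $1$.
\end{propo}

\begin{proof}
There is a finite random $A$ such that $\Psi(t)\le A\sqrt{R_tt}$ for $t\ge1$.
Choose $\kappa>0$ with $3A\sqrt\kappa<w(1/2)$, and let $s$ be large with
$R_s\le\kappa s$. Suppose that the first time $t>s$ at which $|X_t-X_s|=1$
satisfies $t\le2s$. Then $R_t\le R_s+C\le2\kappa s$, and \eqref{eq:two} gives
$s\,w(1/2)\le3A\sqrt\kappa\,s$, which is false. Hence
$R_{2s}\le R_s+C\le2\kappa s$, and we can iterate. It follows that $R_t=O(\log t)$,
so $\Psi(t)=O(t^\eps)$ for every $\eps>0$. Lemma~\ref{l:det} gives the first claim.

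In any case $\Psi(t)=O(t)$. If $w(r)\to\infty$, then \eqref{eq:two} shows that the
oscillation of $X$ on $[s,2s]$ is bounded in $s$. So again $R_t=O(\log t)$.
\end{proof}

\subsection{Trapping with positive probability}

It remains to exclude a linearly growing range when $\alpha<3-d$. In that
scenario, the particle would often meet a potential close to a quadratic
polynomial. We show that it then has a chance of being trapped, however large the
coefficients of the polynomial are.

\begin{propo}\label{p:trap}
Assume (2), and (1) with $\alpha\le2$. Let $\eta,\kappa\in(0,1]$, and let
$\mathcal G$ be a family of smooth functions which is bounded in $C^k$ on every
ball, for every $k$. There is $\pi_0>0$ with the following property. Let $X$ solve
\eqref{eq:gen} with $q=0$, $a=1$, $X_0=0$ and $U_0=P+G$, where $P$ is a polynomial
of degree at most $2$ and $G\in\mathcal G$. If $\PP(\sigma_1>\eta)\ge\kappa$, then
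$\PP(X\text{ is bounded})\ge\pi_0$.
\end{propo}

\begin{proof}
Constants may depend on $W,\eta,\kappa,\mathcal G$, but not on $P$.

\emph{Step 1: the polynomial is almost convex.} In suitable orthonormal
coordinates, $P(x)=P(0)+\sum_j(\frac12\lambda_jx_j^2+\beta_jx_j)$. Up to time
$\sigma_1\wedge\eta$, the drift of $X$ differs from $-\nabla P$ by a bounded amount.
By Girsanov's theorem and the Cauchy--Schwarz inequality, the Gaussian diffusion
with drift $-\nabla P$, started at $0$, lies in the unit ball at time $\eta$ with
probability at least $c$. Its $j$th coordinate at that time has variance
$\int_0^\eta e^{-2\lambda_js}\dd s$ and mean
$-\beta_j\int_0^\eta e^{-\lambda_js}\dd s$, and both must be bounded. So
$\lambda_j\ge-C$ and $|\beta_j|\le Ch_j$, where $h_j=\lambda_j\vee1$.

Move the origin to the point $(-\beta_j/h_j)_j$, and let
$H=\operatorname{diag}(h_j)\ge\mathrm{Id}$. Up to an additive constant, $P$ is the
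sum of $q(x)=\frac12(x,Hx)$ and of a polynomial with bounded coefficients. Thus $X$
solves \eqref{eq:gen} with this $q$, from a point $x$ with $|x|\le r_0$, where $r_0$
is a constant. The new $U_0$ is bounded in $C^k$ on every ball, for every $k$. Let
$\zeta$ be the exit time from the ball of radius $r_0+3$. We will bound
$\PP(\zeta=\infty)$ from below, so we may cut off $U_0$ outside a larger ball.

\emph{Step 2: digging a well.} Let $T$ be a large integer. Modify the process by
imposing
\[
\dd X_t=\dd B_t-(H+T\,\mathrm{Id})X_t\,\dd t\qquad\text{for }t\le T,
\]
and keeping \eqref{eq:gen} afterwards, with the same definition of $U_t$. Before
$\zeta$, the change of drift is bounded by a constant depending on $T$. By
Girsanov's theorem again, it suffices to find $T$, independent of $H$, for which the
modified process has $\zeta=\infty$ with probability at least $1/2$. In the rest of
the proof, constants do not depend on $T$, and \emph{with high probability} refers
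to $T\to\infty$, uniformly in $H$.

On $[0,T]$, the Gaussian process $Z_t=X_t-\E X_t$ starts at $0$ and satisfies
$\E|Z_t-Z_s|^2\le C\min(|t-s|,1/T)$. By Kolmogorov's criterion,
$\E\sup_{[n,n+1]}|Z|^8\le CT^{-2}$. So $\sup_{[0,T]}|X|\le r_0+1$ with high
probability. Next, $W(y)\le C|y|^2$ and $\E|X_s|^2\le Ce^{-2Ts}+C/T$, so that
$\E|U_T(X_T)|\le C$. Finally, the coordinates of $X_T$ are independent Gaussian
variables, with means $x_je^{-(h_j+T)T}$ and variances
\[
\frac{1-e^{-2(h_j+T)T}}{2(h_j+T)} .
\]
Under $m$ they are centred, with variances $1/(2h_j)$. As $h_j\ge1$, the relative
entropy of the first law with respect to the second is at most $C\log T$. Hence the
density $\rho$ of $X_T$ with respect to $m$ satisfies
$\E\log^+\rho(X_T)\le C\log T$. With high probability, we thus have
\[
2U_T(X_T)+\log\rho(X_T)\le T^{1/4}.
\]

\emph{Step 3: staying in the well.} We apply Proposition~\ref{p:rev} on $[T,t]$,
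with $\psi=1$ and $J=0$. For $t\le\zeta$, Corollary~\ref{c:cost}(i) bounds the cost
by $Ct^{1/4}$.

To use the grid argument from time $T$ on, with $M=T$, we check \eqref{eq:hol}
uniformly in $H$. Write $X=Y+D$, where $\dd Y=\dd B-HY\dd t$ and $Y_T=X_T$. Since
$h_j\E(Y_s^j)^2\le C$, the Gaussian process $Y$ satisfies
$\E|Y_t-Y_s|^2\le C|t-s|$. So, with high probability, it is $\frac13$-H\"older with
constant $n$ on $[n,n+1]$, for all $n\ge T$. Moreover,
\[
D_t^j=-\int_T^te^{-h_j(t-s)}\partial_jU_s(X_s)\,\dd s,
\]
whence $|\dot D_t|\le Ct$ for $t\le\zeta$. This gives \eqref{eq:hol} up to time
$\zeta$.

We conclude that, with high probability,
$\int_0^tW(X_t-X_s)\,\dd s\le Ct^{1/4}$ for all $t\in[T,\zeta)$. If $T$ is large,
Lemma~\ref{l:det} gives $|X_t-X_T|\le1$ on this interval. Therefore $\zeta=\infty$.
\end{proof}

\subsection{Almost sure convergence}

\begin{proof}[Proof of Theorem~\ref{th:main}]
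By Propositions~\ref{p:range} and~\ref{p:dich}, it is enough to show that the event
$\Omega_1=\{\liminf R_t/t>0\}$ is negligible when $\alpha<3-d$. Put
\[
\Theta_t(x)=\int_0^t(1+|x-X_s|)^{\alpha-3}\,\dd s .
\]
Then $\sum_{z\in\mathbb Z^d}\Theta_t(z)\le Ct$ and
$\Theta_t(x+y)\le(1+|y|)^{3-\alpha}\Theta_t(x)$. By (1), we also have
$|\nabla^jU_t|\le C_j\Theta_t$ for $j\ge3$. Given $M$, call an index $i$ \emph{calm}
if $\sigma_i<\infty$ and $\Theta_{\sigma_i}(X_{\sigma_i})\le M$. At a calm index,
$U_{\sigma_i}(X_{\sigma_i}+\cdot)$ is the sum of its Taylor polynomial of degree $2$
and of a remainder lying in a family $\mathcal G$ as in Proposition~\ref{p:trap}.
This family depends only on $M$ and $W$.

Every cube of level $0$ visited by time $t$ is within distance $1$ of some
$X_{\sigma_i}$ with $i\le N_t$, and each index accounts for at most $C$ cubes. If $i$
is not calm, the centres $z$ of these cubes satisfy $\Theta_t(z)\ge cM$. There are at
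most $Ct/M$ such centres. So at least $cR_t-Ct/M$ indices $i\le N_t$ are calm.

Let $A_i$ be the event that $i$ is calm and $\sigma_{i+1}-\sigma_i>\eta$. By
Proposition~\ref{p:range}, almost surely on $\Omega_1$ there exist rational $M$ and
$\eta$ such that
\[
\limsup_{n\to\infty}\frac1n\sum_{i\le n}\mathbf 1_{A_i}>0 .
\]
As $A_i\in\mathcal F_{\sigma_{i+1}}$, the law of large numbers for bounded martingale
differences shows that, for some rational $\kappa>0$,
$\PP(A_i\,|\,\mathcal F_{\sigma_i})\ge\kappa$ infinitely often. At these indices, the
strong Markov property of $(U,X)$ and Proposition~\ref{p:trap} give
\[
\PP(X\text{ is bounded}\,|\,\mathcal F_{\sigma_i})\ge\pi_0(M,\eta,\kappa)>0 .
\]
By L\'evy's zero--one law, $X$ is almost surely bounded on $\Omega_1$. This is
possible only if $\PP(\Omega_1)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:weight}]
Multiplying $W$ by a constant, we may assume $a\le1$. We apply
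Proposition~\ref{p:rev} on $[1,t]$, with $q=0$ and $J=0$; by Girsanov's theorem,
$X_1$ has a density. We take $\psi=1$ in case (i), and $\psi$ as in
Proposition~\ref{p:range} in case (ii). Since $a'\le0$ and $\Psi\ge0$, we have
$\mathcal H\ge a(t)\Psi(t)-a(1)\Psi(1)$. Suppose that the cost is $O(t^\eps)$ for
every $\eps>0$. The grid argument then gives $\Psi(t)=O(t^{1-\gamma+\eps})$, and
Lemma~\ref{l:det} concludes the proof.

In case (i), this bound on the cost is Corollary~\ref{c:cost}(i). In case (ii), it
follows from Lemma~\ref{l:code} with $n_*=0$, once we know that $|X_t|=O(\log^2t)$.
To prove the latter, let $z_t$ be the minimizer of $\int_0^tW_0(\cdot-X_s)\,\dd s$,
and let $Y=X-z$. By implicit differentiation, $|\dot z_t|\le C(1+|Y_t|)/t$. Away from
$0$, the process $|Y|$ is a real Brownian motion $\beta$ plus a drift bounded above by
\[
\frac{d-1}{2|Y_t|}-g(t)(c|Y_t|-C)+\frac{C(1+|Y_t|)}t .
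\]
This is at most $-1$ when $t$ and $|Y_t|$ are large. Hence
\[
|Y_t|\le O(1)+\sup_{s\le t}\bigl(\beta_t-\beta_s-(t-s)\bigr)=O(\log t),
\]
and so $|z_t|=O(\log^2t)$.
\end{proof}

\section{The periodic case}\label{s:per}

We now prove Theorem~\ref{th:per}.

\subsection{Case of a local maximum}

Suppose that $W''(0)<0$. By It\^o's formula,
\[
U_t(X_t)=\int_0^tU_s'(X_s)\,\dd B_s-\int_0^tU_s'(X_s)^2\,\dd s
+\frac12\int_0^tU_s''(X_s)\,\dd s .
\]
The sum of the first two terms is a.s.\ bounded above. If $X$ converges, then
$U_s''(X_s)/s\to W''(0)$, so $U_t(X_t)\le-ct^2$ for large $t$. This contradicts
$|U_t|\le Ct$.

\subsection{Case of a local minimum}

Suppose that $W''(0)>0$. We let $X$ start from any point, with any initial potential
$U_0$ in the finite-dimensional space of trigonometric polynomials of degree at most
that of $W$. Write $\|U\|=\sup|U'|$.

\begin{propo}\label{p:large}
There is $M_0$ such that $\PP(X\text{ converges})\ge1/2$ whenever $\|U_0\|\ge M_0$.
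\end{propo}

This implies the theorem. Indeed, let $\|U_0\|\le M_0$, and fix $T$. By Girsanov's
theorem, with probability bounded below, $X$ stays close to $X_0$ until time $T$. Then
$U_T''(X_0)\ge cT-CM_0$, so $\|U_T\|\ge M_0$ if $T$ is large. The probability of
convergence is thus bounded below over all initial conditions. By L\'evy's zero--one
law, it equals $1$.

\begin{proof}[Proof of Proposition~\ref{p:large}]
Let $M=\|U_0\|$, and normalize $U_0(X_0)=0$. Fix $\tau_0\in(0,1)$ such that
$\|U_t\|\ge M/2$ for $t\le\tau_0M$. Let $f$ be the even $C^1$ function with $f(0)=0$
and $f''(x)=2\cdot\mathbf 1_{\{|x|\le M^{-1/4}\}}$, so that $|f'|\le2M^{-1/4}$.

\emph{Step 1: a good event.} With probability tending to $1$ as $M\to\infty$,
uniformly in the initial condition, the following hold.
\begin{enumerate}
\item[(a)] For all $s\le t$, we have $U_t(X_t)\le U_s(X_s)+C(M+t)^{1/16}$.
\item[(b)] For all integers $n\le M$, we have $|B_{n+1}-B_n|\le\log M$.
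\item[(c)] For all integers $n\le\tau_0M$ and all zeros $y$ of $U_n'U_n''$ with
$|y-X_n|\le\pi$, we have $\bigl|\int_n^{n+1}f'(X_t-y)\,\dd B_t\bigr|\le1/4$.
\end{enumerate}
For (a), view the process on the circle, and rotate $(U_0,X_0)$ by a uniform angle.
This does not change the probability of (a), and it makes every $X_s$ uniform. Now use
Proposition~\ref{p:rev} with $\rho=\psi=1$, Corollary~\ref{c:cost}(i) and the grid
argument. Properties (b) and (c) follow from the exponential martingale inequality; in
(c), the points $y$ are $\mathcal F_n$-measurable and their number is bounded.

If the proposition fails, there is a sequence of non-convergent paths satisfying
(a)--(c), with $M\to\infty$. We derive a contradiction, passing freely to
subsequences. From now on the argument is deterministic, and constants may depend on
the sequence.

\emph{Step 2: rescaling.} By the Arzel\`a--Ascoli theorem, $U_{\tau M}/M$ converges,
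uniformly in $\tau\in[0,\tau_0]$, to a non-constant trigonometric polynomial $v_\tau$
which is Lipschitz in $\tau$. By (a) and Helly's theorem, $U_{\tau M}(X_{\tau M})/M$
converges to a non-increasing function $e(\tau)$.

Let $\tau\in(0,\tau_0)$ be a continuity point of $e$, and let $\delta>0$. If $h$ is
small and $M$ is large, the path lies in $\{|v_\tau-e(\tau)|\le\delta\}$ during
$[(\tau-h)M,(\tau+h)M]$. The lengths of the components of this set tend to $0$ with
$\delta$. So the oscillation of $X$ on this time interval tends to $0$ when
$M\to\infty$ and then $h\to0$.

Choose continuity points $\tau_j\downarrow\tau$ with $\tau_j>\tau$. We may assume that
$X_{\tau M}\to x$ and $X_{\tau_jM}\to x_j$ modulo $2\pi$. By the preceding paragraph,
$x_j\to x$ and
\[
v_{\tau_j}''(x_j)=v_\tau''(x_j)+(W''(0)+o(1))(\tau_j-\tau),\qquad
v_{\tau_j}'''(x_j)=v_\tau'''(x_j)+O(\tau_j-\tau).
\]
Suppose that both left-hand sides vanish for all large $j$. Then $v_\tau''(x)=0$,
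$v_\tau''(x_j)\ne0$, and $v_\tau'''(x_j)/v_\tau''(x_j)$ is bounded. This is impossible
for an analytic function. Replacing $(\tau,x)$ by some $(\tau_j,x_j)$, and writing
$v=v_\tau$, we may thus assume that $v''(x)$ and $v'''(x)$ are not both zero.

Fix a short closed interval $I$ centred at $x$, such that $W(y)\ge cy^2$ on $I-I$. Then
fix $h$ so small that, after a translation by a period, $X_t\in I$ for all $t$ in
$\mathcal T=[(\tau-h)M,(\tau+h)M]$. By (b) and the equation of $X$, every interval
$[n,n+1]\subset\mathcal T$ contains a time at which $|U_t'(X_t)|\le2\log M$. We call
such times \emph{critical}. Their existence shows that $v'(x)=0$.

\emph{Step 3: the particle follows a critical point.} We define points $y_t^\pm\in I$
for $t\in\mathcal T$, taking $I$ and then $h$ smaller if necessary. If $v''(x)\ne0$,
then $|U_t''|\ge cM$ on $I$, and we let $y_t^+=y_t^-$ be the unique zero of $U_t'$ in
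$I$.

Otherwise, after a reflection, $v''(x)=0<v'''(x)$. Then $U_t'''\ge cM$ on $I$, and
$U_t'>0$ at both ends of $I$. Also, $U_t''$ has a unique zero $z_t\in I$, with
$|\dot z_t|\le C/M$. The quantity $\gamma_t=U_t'(z_t)=\min_IU_t'$ is $C$-Lipschitz in
$t$. Because of the critical times, $\gamma_t\le C\log M$. If $\gamma_t<0$, let
$y_t^-<y_t^+$ be the two zeros of $U_t'$ in $I$. If $\gamma_t\ge0$, let $y_t^\pm=z_t$.
Thus $U_t(y_t^+)$ is the minimum of $U_t$ on the part of $I$ to the right of $z_t$, and
$U_t(y_t^-)$ is its maximum on the part to the left. Both are Lipschitz in $t$.
Considering separately the sets $\{\gamma_t<0\}$ and $\{\gamma_t\ge0\}$, we find that
their derivatives are almost everywhere $W(y_t^\pm-X_t)+(\gamma_t)_+\dot z_t$.

In both cases we therefore have $|U_t'(y_t^\pm)|\le C\log M$ and
\begin{equation}\label{eq:branch}
\frac{\dd}{\dd t}U_t(y_t^\pm)\ge c|X_t-y_t^\pm|^2-C\frac{\log M}M .
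\end{equation}
At a critical time, $U_t'$ is monotone between $X_t$ and one of the points $y_t^\pm$.
For that sign, $|U_t(X_t)-U_t(y_t^\pm)|\le C\log M$. Take three critical times at mutual
distances at least $hM/2$. Two of them, $t_1<t_2$, have the same sign, which we drop from
the notation. By (a) and \eqref{eq:branch},
\[
\int_{t_1}^{t_2}|X_t-y_t|^2\,\dd t\le CM^{1/16}.
\]
In one unit of time, $U_t'$ changes by $O(1)$. So $y_t$ moves by $O(M^{-1/2})$, thanks
to the lower bound on $|U_t''|$ or on $U_t'''$. Hence there are an integer $n$ and a zero
$y=y_n$ of $U_n'U_n''$ such that
\begin{equation}\label{eq:close}
|U_n'(y)|\le C\log M,\qquad\int_n^{n+1}|X_t-y|^2\,\dd t\le M^{-7/8}.
\end{equation}

\emph{Step 4: this point is a deep minimum.} Apply It\^o's formula to $f(X_t-y)$ on
$[n,n+1]$. The boundary terms are $o(1)$, and the second-order term is $1-o(1)$ by
\eqref{eq:close}. With (c), we get
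\[
\int_n^{n+1}f'(X_t-y)\,U_t'(X_t)\,\dd t\ge\frac12 .
\]
On the other hand, $U_t'(X_t)=U_n''(y)(X_t-y)+O(\log M+M|X_t-y|^2)$. By
\eqref{eq:close}, the integral is at most $2U_n''(y)_+M^{-7/8}+o(1)$. It follows that
$U_n''(y)\ge cM^{7/8}$.

\emph{Step 5: conclusion.} Choose $s\in[n,n+1]$ with $|X_s-y|^2\le M^{-7/8}$. On
$I'=[y-M^{-1/4},y+M^{-1/4}]$, we have $cM^{7/8}\le U_s''\le CM$. In particular,
$U_s(X_s)\le U_s(y)+CM^{1/8}$. As long as the path remains in $I'$ after time $s$,
property (a) gives
\[
cM^{7/8}|X_t-y|^2+\int_s^tW(X_t-X_u)\,\dd u\le C(M+t-s)^{1/8},
\]
and both terms on the left are non-negative. The first term shows that
$|X_t-y|\le CM^{-3/8}$ up to time $s+M$. The second allows us to apply Lemma~\ref{l:det}
to $X_{s+\cdot}$, with $w(r)=cr^2$ and $\theta=1/8$: after time $s+M$, the path moves by
at most $CM^{-7/16}$. So it never leaves $I'$, and by the same lemma it converges. This is
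the desired contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BLR} Bena\"im, M., Ledoux, M. and Raimond, O. (2002). Self-interacting
diffusions. \emph{Probab. Theory Related Fields} \textbf{122} 1--41.

\bibitem{BR} Bena\"im, M. and Raimond, O. (2005). Self-interacting diffusions III:
Symmetric interactions. \emph{Ann. Probab.} \textbf{33} 1716--1759.

\bibitem{CK} Chambeu, S. and Kurtzmann, A. (2011). Some particular self-interacting
diffusions: Ergodic behaviour and almost sure convergence. \emph{Bernoulli}
\textbf{17} 1248--1267.

\bibitem{CLJ} Cranston, M. and Le Jan, Y. (1995). Self attracting diffusions: Two case
studies. \emph{Math. Ann.} \textbf{303} 87--93.

\bibitem{Cr} Crooks, G.E. (1999). Entropy production fluctuation theorem and the
nonequilibrium work relation for free energy differences. \emph{Phys. Rev. E}
\textbf{60} 2721--2726.

\bibitem{DR} Durrett, R.T. and Rogers, L.C.G. (1992). Asymptotic behavior of Brownian
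polymers. \emph{Probab. Theory Related Fields} \textbf{92} 337--349.

\bibitem{G} Gauthier, C.-E. (2016). Self attracting diffusions on a sphere and
application to a periodic case. \emph{Electron. Commun. Probab.} \textbf{21}.
arXiv:1501.04827.

\bibitem{GM} Gauthier, C.-E. and Monmarch\'e, P. Strongly self-interacting processes on
the circle. arXiv:1606.02989.

\bibitem{HR} Herrmann, S. and Roynette, B. (2003). Boundedness and convergence of some
self-attracting diffusions. \emph{Math. Ann.} \textbf{325} 81--96.

\bibitem{HS} Herrmann, S. and Scheutzow, M. (2004). Rate of convergence of some
self-attracting diffusions. \emph{Stochastic Process. Appl.} \textbf{111} 41--55.

\bibitem{HoR} Holbach, S. and Raimond, O. Convergence to the uniform distribution of
moderately self-interacting diffusions on compact Riemannian manifolds.
arXiv:2307.01538.

\bibitem{KK} Kleptsyn, V. and Kurtzmann, A. (2012). Ergodicity of self-attracting
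motion. \emph{Electron. J. Probab.} \textbf{17} 1--37.

\bibitem{LS} Lebowitz, J.L. and Spohn, H. (1999). A Gallavotti--Cohen-type symmetry in
the large deviation functional for stochastic dynamics. \emph{J. Stat. Phys.}
\textbf{95} 333--365.

\bibitem{LZ} Lyons, T.J. and Zheng, W. (1988). A crossing estimate for the canonical
process on a Dirichlet space and a tightness result. \emph{Ast\'erisque}
\textbf{157--158} 249--271.

\bibitem{MT} Mountford, T. and Tarr\`es, P. (2008). An asymptotic result for Brownian
polymers. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{44} 29--46.

\bibitem{NRW} Norris, J.R., Rogers, L.C.G. and Williams, D. (1987). Self-avoiding random
walk: A Brownian motion model with local time drift. \emph{Probab. Theory Related
Fields} \textbf{74} 271--287.

\bibitem{P} Pemantle, R. (2007). A survey of random processes with reinforcement.
\emph{Probab. Surveys} \textbf{4} 1--79.

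\bibitem{PV} Pemantle, R. and Volkov, S. (1999). Vertex-reinforced random walk on
$\mathbb Z$ has finite range. \emph{Ann. Probab.} \textbf{27} 1368--1388.

\bibitem{R97} Raimond, O. (1997). Self-attracting diffusions: Case of the constant
interaction. \emph{Probab. Theory Related Fields} \textbf{107} 177--196.

\bibitem{R09} Raimond, O. (2009). Self-interacting diffusions: A simulated annealing
version. \emph{Probab. Theory Related Fields} \textbf{144} 247--279.

\bibitem{SU} Sagawa, T. and Ueda, M. (2010). Generalized Jarzynski equality under
nonequilibrium feedback control. \emph{Phys. Rev. Lett.} \textbf{104} 090602.

\bibitem{SKF} Seeger, M.W., Kakade, S.M. and Foster, D.P. (2008). Information
consistency of nonparametric Gaussian process methods. \emph{IEEE Trans. Inform.
Theory} \textbf{54} 2376--2382.

\end{thebibliography}
\end{document}
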